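\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\frg}{{\mathfrak g}}
\newcommand{\fra}{{\mathfrak a}}
\newcommand{\frd}{{\mathfrak d}}
\newcommand{\frj}{{\mathfrak j}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\frs}{{\mathfrak s}}
\newcommand{\frsl}{{\mathfrak{sl}}}
\newcommand{\frgl}{{\mathfrak{gl}}}
\newcommand{\frsp}{{\mathfrak{sp}}}
\newcommand{\frso}{{\mathfrak{so}}}
\newcommand{\frosp}{{\mathfrak{osp}}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calW}{{\mathcal W}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
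\DeclareMathOperator{\der}{\mathfrak{der}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Simple modular Lie superalgebras with irreducible odd part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finite dimensional simple Lie superalgebras whose odd part is an
irreducible module for the even part are determined over algebraically
closed fields of characteristic $p>3$, with no assumption on the even
part. They are the analogues of Kac's classical superalgebras with this
property, two superalgebras specific to characteristic $5$, and five
families of superalgebras of vector fields.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Eld06,CE1,CE2}, triple systems, composition superalgebras and
Jordan algebras were used to build and to compare several simple Lie
superalgebras of characteristic $3$ which are absent from Kac's list
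\cite{Kac77}. Most of them have an irreducible odd part. So do the two
exceptional superalgebras of characteristic $5$ in \cite{Eld07,BGL}. It
is natural to ask whether other characteristics hide more examples of
this kind.

The super version of the Kostrikin--Shafarevich conjecture
(\cite[Conjecture 1]{Lei}) predicts that for $p>5$ every simple Lie
superalgebra is obtained, by reduction, truncation and deformation, from
a complex one which is finite dimensional or consists of vector fields.
The closest classification results prescribe much of the structure in
advance: a Cartan matrix in \cite{BGL}, an orthogonal Lie algebra and
its spin module in \cite{Eld07}, or an algebraic supergroup in
\cite{BouZub,Zub}.

Here the simple Lie superalgebras with irreducible odd part, that is,
those whose even part is a maximal subalgebra, will be determined for
all $p>3$ (Theorem \ref{th:main}). The answer is the one predicted by
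the conjecture, together with the two known exceptions for $p=5$. In
characteristic $0$ irreducibility forces the even part to be reductive,
and the problem was solved in \cite{Kac77,SNR}. In characteristic $p$
the even part may involve Lie algebras of Cartan type, graded or not,
and truncated polynomial algebras. In this way three of Shchepochkina's
exceptional superalgebras \cite{Shc} turn up. The Melikyan algebras do
not.

The proof depends on the classification of the simple Lie algebras by
Block, Wilson, Strade and Premet (see \cite{PS}). The arguments with
extreme weights for classical even parts follow the pattern of
\cite{Kac77,SNR}. The use of filtrations and coinduced modules is taken
from the theory of modular Lie algebras (\cite{Bla,Str}).

\smallskip

Section 2 recalls the algebras involved and states the result. Section 3
treats even parts with a nonsimple minimal ideal, by means of orthogonal
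triple systems with coefficients. Section 4 treats classical even parts
and those with several minimal ideals. Section 5 solves the graded
problem for Cartan and Melikyan types, and Section 6 removes the
grading. Section 7 returns to characteristic $3$ and records what is
left open.

\section{Lie algebras and superalgebras of vector fields}

The ground field $k$ is algebraically closed of characteristic $p>3$.
The notation for Lie algebras of Cartan type is that of \cite{Str}. Thus
$\calO=\calO((m))$ is the algebra of divided power series, $X((m))$
($X=W,S,H,K$) are the corresponding Lie algebras of vector fields, and
$\calO(m;\underline n)$, $X(m;\underline n)$ are their truncations.
Write $q_i=p^{n_i}$ and $q=\max q_i$. Let
$x^\tau=\prod x_i^{(q_i-1)}$ be the top monomial, of degree
$\lvert\tau\rvert$, and let $\calO'$ be the span of the other monomials
in $\calO(m;\underline n)$.

The following facts on a nonclassical simple Lie algebra $L$ will be
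used. See \cite{PS} and \cite[Chapters 4, 6, 7]{Str}, \cite{Skr} for the
contact case of (F1), and \cite{KS,BGP} for (F3).

\begin{itemize}
\item[(F1)] Either $p=5$ and $L=\frs$ is a graded Melikyan algebra, or
$L$ is a filtered subalgebra of $X((m))$ with
$\frs=X(m;\underline n)^{(2)}\subseteq\gr L\subseteq X(m;\underline n)$.
One may take $L=\frs$ unless $X=S$ or $H$. Write
$\frs=\oplus_{i=-\mu}^{\sigma}\frs_i$. Here $\mu=1$ for $W,S,H$, $\mu=2$
for $K$, and $\mu=3$ for the Melikyan algebras.

\item[(F2)] $\frd=\der\frs$ is spanned by $X(m;\underline n)$ (or the
Melikyan algebra), the degree derivation $\Delta$, and the span $\frp$
of the $\partial_i^{p^j}$, $0<j<n_i$. The latter are iterated $p$th
powers of elements of $\frs_-=\oplus_{i<0}\frs_i$, and they commute with
$\frs_-\oplus\frs_0$. The centralizer of $\frs_-$ is
$\frs_{-\mu}\oplus\frp$. Any nonzero homogeneous $d$ in this centralizer
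satisfies $[d,\frs]\supseteq\frs_0$.

\item[(F3)] $\frs_+=\oplus_{i>0}\frs_i$ is generated in degrees $\leq g$,
where $g=q/p$ for $W$ ($m\geq2$), $S$ and $H$. For the Melikyan algebras
one may take $g=2$ if $q=5$, and $g=3q/5$ otherwise.
\end{itemize}

Recall that a Melikyan algebra is
$\calO(2;\underline n)\oplus W(2;\underline n)\oplus\widetilde
W(2;\underline n)$, with $[f,\tilde E]=fE$. The $x_i$ have weight $3$,
and $\partial_i$, $1$, $\tilde\partial_i$ have degrees $-3$, $-2$, $-1$.
The last assertion in (F3) follows from the one for $W(2;\underline n)$.
Indeed, $[\frs_1,\frs_2]=\frs_3$, and the first summand is an
irreducible $W(2;\underline n)$-module whose brackets generate the
third.

By (F2), $\der L$ is filtered with $\gr\der L\subseteq\frd$. For a
module $U$ over the degree zero part of $X((m))$, the module of tensor
fields $\calT(U)=\calO\otimes U$ is coinduced from $U$. Hence:
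\begin{equation}\label{eq:coind}
\parbox{4.4in}{evaluation at the origin identifies the $L$-homomorphisms
into $\calT(U)$ with the $L_{(0)}$-homomorphisms into $U$.}
\end{equation}

\smallskip

Let $\Omega^i(\lambda)$ denote the $i$-forms twisted by
$\lambda\dv$. Let $(V,\langle.\vert.\rangle)$ be a symplectic plane, and
put $\gamma_{u,v}=\langle u\vert.\rangle v+\langle v\vert.\rangle u$.
Consider the following Lie superalgebras $\calG$. They are the divided
power versions of well-known complex ones (\cite{Shc,Kac98,ChK}).

\begin{itemize}
\item $K(2r+1\vert1)$, $r\geq0$. The even part is $K((2r+1))$, which is
$W((1))$ for $r=0$. The odd part consists of the densities whose squares
are generating functions, and $[f,g]=D_K(fg)$.
\item $H(2r\vert1)=H((2r))\oplus\calO$, with $[f,g]=D_H(fg)$.
\item $E(4,4)=W((4))\oplus\Omega^1(-\frac12)$, with
$[x,y]=x\wedge dy+y\wedge dx$.
\item $E(5,10)=S((5))\oplus\{\text{closed $2$-forms}\}$, with
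$[x,y]=x\wedge y$.
\item $E(3,6)=\bigl(W((3))\ltimes(\frsp(V)\otimes\calO)\bigr)\oplus
\bigl(V\otimes\Omega^1(-\frac12)\bigr)$, with
\[
[u\otimes x,v\otimes y]=\tfrac12\gamma_{u,v}\otimes(x\wedge dy+y\wedge
dx)+\langle u\vert v\rangle\,x\wedge y .
\]
\end{itemize}
Here $\Omega^{m-1}(-1)=W((m))$ and $\Omega^m(-1)=\calO$.

\begin{definition}
A finite dimensional subalgebra of $\calG$ is \emph{ample} if its even
part contains all of $\calG_{\bar0}$ modulo terms of positive degree,
and its odd elements take all possible values at the origin.
\end{definition}

This is the position which the Lie algebras of Cartan type occupy in
$X((m))$.

\begin{theorem}\label{th:main}
Let $\frg$ be a finite dimensional simple Lie superalgebra over an
algebraically closed field of characteristic $p>3$, whose odd part is a
nonzero irreducible module for the even part. Then, up to isomorphism,
one of the following holds:
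\begin{enumerate}
\item[(i)] $\frg$ is $\frosp(m\vert2n)$ $(m,n\geq1$, $m\ne2)$,
$\mathfrak{psq}(n)$ $(n\geq3$, $p\nmid n)$, $D(2,1;\alpha)$, $G(3)$ or
$F(4)$.
\item[(ii)] $p=5$ and $\frg$ is $\mathfrak{brj}(2;5)=\frsp_4\oplus(12)$
or $\mathfrak{el}(5;5)=\frso_{11}\oplus spin_{11}$.
\item[(iii)] $\frg$ is an ample subalgebra of $K(2r+1\vert1)$,
$H(2r\vert1)$, $E(3,6)$, $E(4,4)$ or $E(5,10)$.
\end{enumerate}
\end{theorem}

\begin{remark}
All five families in (iii) occur. Take as even part a simple
$K(2r+1;\underline n)$, or $W(4;\underline n)$,
$S(5;\underline n)^{(1)}$, or
$W(3;\underline n)\ltimes(\frsp(V)\otimes\calO(3;\underline n))$. The
constant odd fields generate an irreducible module for it, which serves
as odd part. For $H(2r\vert1)$, let $P$ be the group algebra of a
symplectic space $(\mathbb F_p^{2r},\omega)$, with
$\{e_\alpha,e_\beta\}=\omega(\alpha,\beta)e_{\alpha+\beta}$, and take
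$(P/k1)\oplus\{P,P\}$.
\end{remark}

From now on $\frg=A\oplus M$ is as in the theorem, with even part $A$.
By simplicity, $A=[M,M]$ acts faithfully on $M$. The Jacobi identity for
odd elements reads
\begin{equation}\label{eq:J}
[x,y]z+[y,z]x+[z,x]y=0 .
\end{equation}
Together with the invariance of the bracket it gives
\begin{equation}\label{eq:iso}
[x,x]=0\quad\Longrightarrow\quad [x,M]x=0\ \text{ and }\ [x,Ax]=0 .
\end{equation}
Let $D$ be the restricted subalgebra of $\der\frg$ generated by $A$.

\begin{lemma}\label{le:ss}
$A$ is semisimple and $D$ acts faithfully on its socle. In particular,
an element of $D$ which is nilpotent on the socle is nilpotent on $M$.
\end{lemma}
\begin{proof}
An even derivation vanishing on $A$ is a scalar $c$ on $M$, and $2c=0$
because $[M,M]\ne0$. So $D$ is faithful on $A$. The $p$th power of any
element of an abelian ideal is then $0$. Such an ideal therefore kills a
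nonzero submodule of $M$, and is $0$. Finally, a derivation of $A$ which
kills the socle maps $A$ into the centralizer of the socle, which is
$0$.
\end{proof}

By Block's theorem \cite{Blo}, each minimal ideal of $A$ has the form
$L\otimes O$, with $L$ simple and $O$ a truncated polynomial algebra.
Theorem \ref{th:main} is thus the union of Theorems \ref{th:E36},
\ref{th:classical}, \ref{th:several} and \ref{th:Cartan} below.

\section{Orthogonal triple systems with coefficients}

Assume in this section that $I=L\otimes O$ is a minimal ideal of $A$
with $O\ne k$. Then $D$ acts on the centroid $O$ of $I$ with no proper
nonzero invariant ideal. Let $\frj$ be the maximal ideal of $O$, and let
$K$ be its stabilizer in $D$.

\begin{lemma}
$M$ is a free $O$-module, compatibly with the action of $D$, and
$(fa)x=f(ax)=a(fx)$ for $f\in O$, $a\in I$, $x\in M$. Moreover,
$M/\frj M$ is an irreducible $K$-module.
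\end{lemma}
\begin{proof}
Since $L\otimes\frj$ acts nilpotently, $M/(L\otimes\frj)M$ has an
irreducible $K$-quotient $U$. So $M$ embeds in the restricted coinduced
module $\hat U$. This is a free module, with fiber $U$, over the algebra
coinduced from $k$. The algebra $O$ embeds in the latter, and equals it
because $\dim D/K\leq\dim\frj/\frj^2$. The map
$(f,a,x)\mapsto(fa)x-f(ax)\in\hat U$ is equivariant and projects to $0$
in $U$, so it vanishes. Hence $M=IM$ is an $O$-submodule, and
$M=\hat U$ by Nakayama's Lemma.
\end{proof}

\begin{lemma}
$L=\frsp(V)$, $A=I\oplus B$ with $B$ the centralizer of $L$, and
$M=V\otimes T$. The bracket is
\begin{equation}\label{eq:gT}
[u\otimes x,v\otimes y]=-\gamma_{u,v}\otimes(x\vert y)+\langle u\vert
v\rangle d_{x,y},
\end{equation}
with $(x\vert y)\in O$ symmetric and $d_{x,y}\in B$ skew-symmetric. For
$f\in O$,
\begin{gather}
d_{x,y}z+d_{x,z}y=(x\vert y)z+(x\vert z)y-2(y\vert z)x,\label{eq:OTS}\\
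d_{fx,y}=d_{x,fy},\qquad (fx\vert y)=f(x\vert y)-\tfrac12d_{x,y}(f).
\label{eq:Olin}
\end{gather}
\end{lemma}
\begin{proof}
For $x,y\in M$ and $f\in O$, consider the derivation
$Q(x,y)=\ad[x,fy]-f\ad[x,y]$ of $I$, and let $g=[x,y](f)\in O$.
Invariance of the bracket under $s\otimes f$ and $s\in L$ gives
\begin{align}
Q(y,sx)+Q(x,sy)&=-\ad(gs),\label{eq:Q}\\
Q(sx,y)+Q(x,sy)&=-\ad\bigl(Q(x,y)s\bigr).\notag
\end{align}
So $Q(x,y)s=gs$ whenever $sx=0$. If $L\ne\frsl_2$, it has a nonabelian
subalgebra of $\ad$-nilpotent elements: the positive root spaces, or
$L_{(1)}$. This subalgebra kills some $x\ne0$. The invariant pairing
$M\times M\to\der O$ is nonzero, hence nondegenerate, so $y$ and $f$ can
be chosen with $g\ne0$. Applying $Q(x,y)$ to a nonzero bracket $[s,t]$
in the subalgebra gives $2g[s,t]=g[s,t]$, a contradiction.

Hence $L=\frsl_2$. Its derivations are inner, so $A=I\oplus B$. As $O$
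and $B$ commute with $L$, we have $M=U\otimes T$ for a nontrivial
restricted irreducible $L$-module $U$. Up to scalars there is one
invariant form $(.\vert.)$ on $U$ and one equivariant map
$\gamma:U\times U\to L$. The latter is given by
$\operatorname{tr}(\gamma(u,v)t)=(tu\vert v)$. Now \eqref{eq:Q} takes
the form $a\gamma(su,v)+b\gamma(u,sv)=g(u\vert v)s$, with $a,b,g\in O$,
and $g\ne0$ for a suitable choice. That is,
$a\,ts-b\,st=g\operatorname{tr}(st)$ on $U$. Taking $s=t$ semisimple
gives $a\ne b$. Taking $s=t$ nilpotent then gives $s^2=0$ on $U$. So
$U=V$.

The bracket therefore has the form \eqref{eq:gT}, and \eqref{eq:J} gives
\eqref{eq:OTS}, exactly as for the orthogonal triple systems in
\cite[\S4]{CE2}. The invariance under $s\otimes f$ gives
\eqref{eq:Olin}.
\end{proof}

\begin{theorem}\label{th:E36}
If $A$ has a minimal ideal which is not simple, then $\frg$ is an ample
subalgebra of $E(3,6)$.
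\end{theorem}
\begin{proof}
Put $\omega_f(x,y)=d_{x,y}(f)$. Computing $(fgx\vert y)$ in two ways
shows that $\omega_f$ is $O$-bilinear. Let
$\theta=d_{fx,y}-fd_{x,y}\in\End(T)$. Replacing $y$ by $fy$ in
\eqref{eq:OTS} gives
\begin{equation}\label{eq:theta}
\theta z=\tfrac12\omega_f(x,y)z+\omega_f(y,z)x+\omega_f(z,x)y .
\end{equation}
The map $\Lambda^2T\to\der O$ is equivariant under $d_{fx,y}$ and
$d_{x,y}$. Therefore
\[
\omega_g(\theta z,w)+\omega_g(z,\theta w)=-\omega_f(z,w)\omega_g(x,y).
\]
By \eqref{eq:theta} this says that $\omega_f\wedge\omega_g=0$.

Let $E=T/\frj T$, and let $\Sigma\subseteq\Lambda^2E^*$ be the span of
the forms induced by the $\omega_f$. It is nonzero, because $A$ does not
preserve $\frj$. It consists of decomposable forms. Hence $\Sigma$ is a
line, or $\alpha\wedge F$ with $\dim\Sigma\geq2$, or $\Lambda^2F$ with
$\dim F=3$ (here $\alpha\in E^*$ and $F\subseteq E^*$). The centralizer
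of $L$ in $K$ preserves $\Sigma$ and acts irreducibly on $E$. So the
common kernel of $\Sigma$ is $0$. The second case is excluded, since
there $k\alpha=\{\beta:\beta\wedge\Sigma=0\}$ would be invariant. Thus
$\dim E=2$, or $\dim E=3$ and $\Sigma=\Lambda^2E^*$.

Suppose $T$ has a basis $\{x,y\}$ over $O$. Then $B$ is spanned by the
elements $d_{fx,y}=fd_{x,y}-\frac12\omega_f(x,y)$. For an eigenvector
$z$ of $d_{x,y}$, the space $V\otimes Oz$ is a proper submodule of $M$.
So the rank of $T$ is $3$.

Now $\Lambda^2_OT\to B\to\der O$ is a split injection, and the first map
is onto. Thus the stabilizer $B_{(0)}$ of $\frj$ has codimension $3$,
and $B/B_{(0)}\cong\Lambda^2E$. Since
$\frgl(E)\cong\frgl(\Lambda^2E)$, the $B_{(0)}$-module $E$ is the fiber
of $\Omega^1(-\frac12)$. Coinduction (\cite{Bla}) gives maps
\[
B\to W((3)),\qquad O\to\calO,\qquad T\to\Omega^1(-\tfrac12).
\]
They respect multiplication by $O$ and send $d_{x,y}$ to $x\wedge y$,
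since this is true at the origin.

Let $\delta(x,y)\in\calO$ be the difference between the image of
$(x\vert y)$ and $-\frac12(x\wedge dy+y\wedge dx)$. Both satisfy
\eqref{eq:OTS}, so $\delta(x,y)y=\delta(y,y)x$. Hence $\delta(y,y)=0$
for $y\notin\frj T$, and so $\delta=0$. This gives a homomorphism
$\frg\to E(3,6)$ with ample image, which is injective by simplicity.
\end{proof}

\section{Classical even parts}

Let $G$ be a simply connected simple group, with root system $\Phi$,
Weyl group $\calW$ and highest root $\theta$. Put $\Phi_0=\Phi\cup\{0\}$.
Weights are numbered as in Bourbaki.

\begin{lemma}\label{le:G}
Let $U$ be a restricted irreducible $G$-module, with highest and lowest
weight vectors $x,y$. Let $Y$ be $\Lie(G_{\ad})$, or the natural module
of $G=SL_m$ or $Sp_m$. Any $\Lie(G)$-equivariant bilinear map
$U\times U\to Y$ is $G$-equivariant, and it is determined by its value
at $(x,y)$.
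\end{lemma}
\begin{proof}
The vector $x\otimes y$ generates $U\otimes U$ over $\Lie(G)$, which
gives the last assertion. These maps form a $G$-module whose weights are
divisible by $p$. Up to a common shift they are weights of $Y$. A
nonzero weight would differ from one of its reflections by a nonzero
multiple of $p\alpha$, $\alpha\in\Phi$. No two weights of $Y$ do so.
\end{proof}

Let $L$ be classical simple, so that $\der L=\Lie(G_{\ad})$. A
restricted irreducible module for an algebra between $L$ and $\der L$ is
generated by a highest weight vector, and its dual by a lowest one. So
it is irreducible for $L$, and by Curtis' theorem it is a restricted
irreducible $G$-module.

\begin{theorem}\label{th:classical}
If the socle of $A$ is classical simple, then $\frg$ is
$\frosp(1\vert2l)$, or $\mathfrak{psq}(l+1)$ with $p\nmid l+1$, or one
of the two superalgebras in Theorem \ref{th:main}(ii).
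\end{theorem}
\begin{proof}
Let $\lambda$ be the highest weight of $M$. By Lemma \ref{le:G},
$h=[x,y]\ne0$ determines the bracket. Its weight $\lambda+w_0\lambda$
changes sign under $-w_0$, so it is not a root. Hence
$\lambda=-w_0\lambda$ and $h$ lies in the Cartan subalgebra. Since the
bracket is symmetric, $w_0h=h$ if $M$ is orthogonal, and $w_0h=-h$ if
$M$ is symplectic. In particular, $M$ is symplectic if $w_0=-1$. Also
$\alpha_i(h)=0$ whenever $\langle\lambda,\alpha_i^\vee\rangle=0$.

If $[x,x]\ne0$, then $2\lambda\in\Phi$ and $\frg=\frosp(1\vert2l)$.
Assume $[x,x]=0$, so that $hx=0$. If $p$ does not divide the determinant
of the Cartan matrix, this gives
\begin{equation}\label{eq:num}
\lambda\in\mathbb Z\omega_i\quad\Longrightarrow\quad
\langle\omega_i,\omega_i^\vee\rangle=0\ \text{in }k .
\end{equation}
The space $[x,M]$ is stable under a Borel subgroup. So $e_\theta=[x,z]$
for some $z$ of weight $\theta-\lambda$. Let $\nu\in\calW\lambda$ with
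$\langle\nu,\theta^\vee\rangle>0$. A vector $t\ne0$ of weight $-\nu$ is
not killed by $e_\theta$, because the stabilizer of $kt$ is the usual
parabolic subalgebra. Then \eqref{eq:J} for $x,z,t$ gives
\begin{equation}\label{eq:star}
\lambda-\nu\in\Phi_0\quad\text{or}\quad\lambda+\nu-\theta\in\Phi_0 .
\end{equation}

\smallskip
\noindent\emph{Type $C_l$, $l\geq1$.} Here $\lambda=(a_1,\dots,a_l)$ has
odd sum, and $a_2\ne0$ by \eqref{eq:num}. The weight
$\nu=(a_2,-a_1,a_3,\dots)$ leaves only
$\lambda=\omega_j$ and $\lambda=(2,1,0,\dots)$. The case $j=3$
contradicts \eqref{eq:num}. For $j\geq5$ take $\nu=(1,-1,-1,1,1,\dots)$.
In the second case, $\nu=(1,0,2,0,\dots)$ excludes $l\geq3$.

So $l=2$ and $\lambda=(2,1)$. Since $hx=0$, one may assume
$\alpha_1(h)=3$ and $\alpha_2(h)=-4$. Let $e_i,f_i$ be the Chevalley
generators. Then $[f_1x,f_2x]=0$ by weights, and \eqref{eq:J} for
$f_1x,f_2x,y$ gives $3f_1f_2x-4f_2f_1x=0$. Applying $e_1$ gives
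$5f_2x=0$. So $p=5$. The bracket is unique up to a scalar, so
$\frg=\mathfrak{brj}(2;5)$.

\smallskip
For the other types, $n=\langle\lambda,\theta^\vee\rangle$ is at most
$2$. To see this, note that the second option in \eqref{eq:star}
requires $n+\langle\nu,\theta^\vee\rangle\leq4$, with equality only if
$\lambda+\nu=2\theta$. Suppose $n\geq3$. Taking $\nu=s_\gamma\lambda$
shows that $\lvert\langle\lambda,\gamma^\vee\rangle\rvert\leq1$ for all
roots $\gamma\perp\theta$. Write $\theta=\beta+\beta'$ with long roots,
and let $b\geq b'$ be the values of $\lambda$ on their coroots. Then
$b+b'=n$ and $b\geq2$. If $b'>0$, then $\nu=s_\beta\lambda$ gives $b=2$
and $\lambda=\theta+\beta$, whence $b=3$, which is absurd. So these
values are always $0$ and $n$. A reflection $s_\gamma$,
$\gamma\perp\theta$, changes them by at most $1$. Hence they are
constant on orbits of the stabilizer of $\theta$. But
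$\beta'=(-w_0)(w_0s_\theta)\beta$, so $b=b'$, a contradiction.

Thus $n\leq2$. If $n=2$ and $\langle\nu,\theta^\vee\rangle=2$, then
\eqref{eq:star} says that $\lambda-\nu\in\Phi_0$ or
$\lambda+\nu=2\theta$. The cases are as follows.

\begin{itemize}
\item $G_2$, $F_4$ and $E_8$ have no symplectic irreducible modules.

\item $E_7$: $\lambda=\omega_7$ contradicts \eqref{eq:num}, the value
being $3/2$. For $\lambda=\omega_2$, the weight $\lambda-\theta$ is a
half-spin weight of $\theta^\perp=D_6$, and changing four signs
contradicts \eqref{eq:star}.

\item $E_6$: $\lambda=\omega_2$ contradicts \eqref{eq:num}. For
$\lambda=\omega_1+\omega_6$, the weight $\lambda-\theta$ is a root of
$\theta^\perp=A_5$, and replacing it by an orthogonal root contradicts
\eqref{eq:star}.

\item $D_l$, $l\geq5$ odd: $\lambda$ is $2\epsilon_1$ or
$\epsilon_1+\dots+\epsilon_j$, $j<l$. By \eqref{eq:num} only $j\geq4$
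remains, and changing the sign of $\epsilon_j$ contradicts
\eqref{eq:star}.

\item $B_l$ ($l\geq3$) and $D_l$ ($l\geq4$ even): as $M$ is symplectic,
one may take $\lambda=(n-\frac12,\frac12,\dots,\frac12)$, with
$l\equiv1,2$ or $l\equiv2$ modulo $4$, respectively. Change three
(respectively four) of the last $l-2$ signs. Then \eqref{eq:star} forces
$n=1$ and $l\leq8$. By \eqref{eq:num}, $p\mid l$. So $p=5$, the type is
$B_5$, and $\frg=\mathfrak{el}(5;5)$.

\item $A_l$, $l\geq2$: if $n=1$, then $l=2j-1$ and $\lambda=\omega_j$.
Here \eqref{eq:star} gives $j\leq4$, which contradicts \eqref{eq:num}.
If $n=2$, permuting the inner coordinates leaves $\lambda=\theta$, or
$l=3$ and $\lambda=2\omega_2$. The latter contradicts \eqref{eq:num}.
For $\lambda=\theta$, the condition $w_0h=h$ determines $h$ up to a
scalar. So the bracket, pulled back to $\frsl_{l+1}$, is a multiple of
$(a,b)\mapsto ab+ba\in\mathfrak{pgl}_{l+1}$. This does not vanish on the
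identity matrix. Hence $p\nmid l+1$ and $\frg=\mathfrak{psq}(l+1)$.
\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{le:OTS}
Suppose $A=\frsp(V)\oplus B$ and $M=V\otimes T$, where $B$ has a simple
socle $L$. Then $\frg$ is $\frosp(m\vert2)$, $G(3)$ or $F(4)$.
\end{lemma}
\begin{proof}
Here $T$ is an orthogonal triple system. That is, \eqref{eq:gT} and
\eqref{eq:OTS} hold with $O=k$, and the form is nondegenerate.

By \eqref{eq:OTS}, the expression
$(d_{x,y}z\vert w)-(x\vert z)(y\vert w)+(y\vert z)(x\vert w)$ is
alternating. So $(d_{x,y}z\vert w)=\sum(a_ix\vert y)(b_iz\vert w)$ for a
symmetric invariant tensor $C=\sum a_i\otimes b_i\in B\otimes B$.
Moreover, $C(y\otimes y)=-y\otimes y$ for isotropic $y$.

Suppose $L$ is not classical. The factors of the leading term of $C$
span a self-dual $\frs$-submodule of $\frd$. This submodule contains
$\frs$. It has no trivial submodule, hence no trivial quotient, so it
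equals $\frs$. The leading term therefore has degree $\sigma-\mu>0$, and
$C\in B_{(1)}\otimes B+B\otimes B_{(1)}$. But a nonzero $y$ in the last
nonzero term of the chain $B_{(1)}^jT$ is isotropic and killed by
$B_{(1)}$. This is a contradiction.

So $L$ is classical. Let $\lambda$ be the highest weight of $T$, and let
$x,y$ be its extreme vectors with $(x\vert y)=1$. Put $h=d_{y,x}$. Then
$hx=x$. By \eqref{eq:OTS} and Lemma \ref{le:G}, $h$ acts as $1$ on each
weight $\nu\ne\pm\lambda$ with $\lambda-\nu\notin\Phi$. Its eigenvalues
on $\nu$ and $-\nu$ are opposite. Hence
\begin{equation}\label{eq:pm}
\lambda-\nu\in\Phi\quad\text{or}\quad\lambda+\nu\in\Phi
\qquad\text{for all weights }\nu\ne\pm\lambda .
\end{equation}
By \cite{Pre}, the weights of $T$ are the same as in characteristic $0$.
Suppose $\langle\lambda,\beta^\vee\rangle\geq2$ for a root
$\beta\ne\lambda$. Then $\nu=\lambda-2\beta$ shows that
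$\lambda-\beta$ is half a root. This forces type $C$ and $T$ symplectic,
which is false. So $\lambda$ is the highest short root or is minuscule.

In the first case, outside $G_2$, three short roots with
$\lambda+\nu+\nu'=0$ would give $3=0$. So the type is $B_l$ ($l\geq1$)
or $G_2$. In the second case, \eqref{eq:pm} and the orthogonality of $T$
leave the natural modules of $D_l$, $l\geq3$ (up to triality), and the
spin modules of $B_3$ and $B_4$. For $B_4$, the four weights with three
minus signs add up to $-2\lambda$, which gives $4=-2$. In the remaining
cases $hx=x$ determines $h$, and $h$ determines the bracket.
\end{proof}

\begin{theorem}\label{th:several}
If the socle of $A$ is a sum of at least two simple ideals, then $\frg$
is orthosymplectic, $D(2,1;\alpha)$, $G(3)$ or $F(4)$.
\end{theorem}
\begin{proof}
Split the socle as a sum $I_1\oplus I_2$ of nonzero ideals. Since $I_i$
is an ideal, all composition factors of $M$ over $I_i$ are isomorphic to
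one faithful module $U_i$. Suppose that in every splitting some $U_i$
has dimension $2$. Then either Lemma \ref{le:OTS} applies, or
$A=\frsp(V)^3$ and $M=V^{\otimes3}$. In the latter case the bracket has
three coefficients, \eqref{eq:J} says that their sum is $0$, and
$\frg=D(2,1;\alpha)$. So assume $\dim U_1,\dim U_2\geq3$.

Let $R_i\subseteq\End(M)$ be the associative algebra generated by $I_i$.
The pairing $M\times M\to A/I_i$ is nondegenerate and $I_i$-invariant.
So $R_i$ has an involution which is $-1$ on $I_i$. By \cite{Taf}, its
radical has a complement $\End(U_i)$ stable under the involution. Hence
$M=U_1\otimes U_2\otimes F$. Each $U_i$ carries a nondegenerate
symmetric or alternating form, and this form is a tensor factor of every
$I_i$-invariant pairing on $M$. Write $\bar s$ for the component of
$s\in I_1$ in $\End(U_1)$.

Fix $a,b,c\in U_2$ with $(a\vert b)\ne0$, $c\ne0$ and $c\perp a,b$. Fix
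$e''\ne0$ such that the radical of $R_1$ kills
$U_1\otimes U_2\otimes e''$. Let
\[
x=u\otimes a\otimes e,\quad y=v\otimes b\otimes e',\quad
z=w\otimes c\otimes e'',\qquad (u\vert v)=0 .
\]
Then $s=[x,y]\in I_1$, while $[x,z],[y,z]\in I_2$. So \eqref{eq:J} gives
$\bar sw=\alpha(u\vert w)v+\beta(v\vert w)u$, where $\alpha,\beta$
depend only on $e,e'$. Since $\bar s$ is skew, it is $\alpha$ times the
standard skew operator $\sigma_{u,v}$.

Suppose $\alpha$ is always $0$. Then the component of the bracket in
$\der I_1$ has the form on $U_1$ as a factor. So $s\in I_1$ acts on this
component only through $s-\bar s$, which lies in the radical. Thus
$I_1$ acts nilpotently on itself, which is false. Hence $\bar I_1$
contains all these $\sigma_{u,v}$, and $I_1$ is $\frso(U_1)$ or
$\frsp(U_1)$. The same holds for $I_2$.

These algebras have no outer derivations. So $A=I_1\oplus I_2$ and
$M=U_1\otimes U_2$, and the bracket is
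$\alpha_1(a\vert b)\sigma_{u,v}+\alpha_2(u\vert v)\sigma_{a,b}$. Its
symmetry forces the two forms to be of opposite kinds, and \eqref{eq:J}
fixes $\alpha_1/\alpha_2$. Thus $\frg$ is orthosymplectic.
\end{proof}

\section{Graded even parts of Cartan and Melikyan type}

Let $\fra$ be a graded restricted subalgebra with
$\frs+\frp\subseteq\fra\subseteq\frd$. From now on $V$ denotes
$\frs_{-1}$, the natural module for $\frs_0'=[\frs_0,\frs_0]$. All
modules in this section are finite dimensional, graded and restricted.

Let $N=N_0\oplus\dots\oplus N_\ell$ be an irreducible $\fra$-module with
$\frs N\ne0$, graded from its lowest component $U=N_0$. It is faithful,
so $\ell\geq\sigma$. It is the submodule generated by the constants in
the truncated tensor fields of type $U$, and $\frs_0U\ne0$. It is
generated by $N_\ell$ under $\frs_-$. Call $U$ \emph{small} if it is
$k$, $V$ or $V^*$ as a module for $\frs_0'$.

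Suppose $N$ lies in the odd part of a graded Lie superalgebra with even
part $\fra$. Let $u\in U$ be a highest weight vector, and let $x$ be
homogeneous with $0\ne d=[u,x]\in\frs_{-\mu}\oplus\frp$. For $a\in\frs$
of degree $-\deg d$ and $u'\in U$, identity \eqref{eq:J} gives
\begin{equation}\label{eq:key}
[d,a]u'+[u,au']x\in\fra_0u .
\end{equation}

\begin{lemma}\label{le:small}
Suppose every element of $\frs_0'$ is $[d,a]$ for some $a$ with
$[u,aU]=0$. Then $U$ is small.
\end{lemma}
\begin{proof}
By \eqref{eq:key}, $\frs_0'U\subseteq\fra_0u$. If $\dim U>1$, then
$U=\fra_0u$, so the highest and lowest weights differ by a root. In
types $A$ and $C$ this happens only for $V$ and $V^*$.
\end{proof}

\begin{theorem}\label{th:graded}
Let $\fra\oplus N$ be a Lie superalgebra with $[N,N]\ne0$ and
$[N_i,N_j]\subseteq\fra_{i+j-\kappa-\mu}$ for a fixed integer $\kappa$.
Then one of the following holds, up to a scalar factor in the bracket:
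\begin{enumerate}
\item[(a)] $\frs$ is $W(1;\underline n)$ or of type $K$, $\dim U=1$ and
$\kappa=0$.
\item[(b)] $\frs=W(4;\underline n)$, $N\subseteq\Omega^1(-\frac12)$,
$\kappa=1$, and $[u,z]=u\wedge dz$ on $U\times N_1$.
\item[(c)] $\frs=S(5;\underline n)^{(1)}$, $U=\Lambda^2V^*$, $\kappa=0$,
and $[u,u']=u\wedge u'$ on $U$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: general restrictions.} Since $N_\ell$ generates $N$ under
$\frs_-$, one has $[u,N_\ell]\ne0$ for any $0\ne u\in U$. For the same
reason, $[N_i,N_j]\subseteq\frs$ if $i+j<\ell$.

Suppose $\ell<\kappa$. Take $w\in N_\ell$ and $u\in U$ with
$0\ne d=[w,u]\in\frp$. For $s\in\frs_0$ choose a homogeneous $a$ with
$[d,a]=s$, and put $z=au$. Then $[w,z]=-s$. Also $[z,z]=0$, because
$2\deg a<\sigma\leq\ell<\kappa$. So $sz=0$ by \eqref{eq:iso}, and
applying $d$ gives $s^2u=0$. This holds for generic $u$, so $s^2U=0$ for
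all $s\in\frs_0$. Then the diagonal torus, and hence $\frs_0$, kills
$U$. This contradiction shows that $\kappa\leq\ell$.

Therefore $[N,N]$ has no component in $\frp$. Hence $\kappa\geq0$, and
\begin{equation}\label{eq:low}
[N_i,N_j]=0\ \text{ if }i+j<\kappa,\qquad
[u,N_\kappa]\ne0\ \text{ if }0\ne u\in U .
\end{equation}
If $\kappa>0$, then \eqref{eq:iso} applies to every $u\in U$. In types
$W$ and $K$, the element $\Delta\in\frs_0$ acts on $U$ as a scalar $c$,
and
\begin{equation}\label{eq:euler}
2c+\kappa+\mu=0\quad\text{in }k .
\end{equation}

Next, if $U$ generates $N$ under $\frs_+$, and $g$ is as in (F3), then
\begin{equation}\label{eq:bound}
\kappa\leq2\mu+g .
\end{equation}
Indeed, let $i+j=\kappa$ with $i,j>\mu$. By \eqref{eq:J} and
\eqref{eq:low}, $[N_i,N_j]\subseteq\frs_{-\mu}$ kills $N_\mu$. So
$[N_i,N_j]=0$, by (F2). Now $N_\kappa$ is spanned by elements
$a_1\cdots a_tu'$ with $1\leq\deg a_i\leq g$, and
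\[
[u,a_1\cdots a_tu']=\pm[a_h\cdots a_1u,\,a_{h+1}\cdots a_tu'] .
\]
If $\kappa>2\mu+g$, some $h$ makes both degrees on the right exceed
$\mu$. This contradicts \eqref{eq:low}.

\smallskip
\emph{Step 2: $\mu=1$ and $\kappa=0$.} For $m=1$ this is (a). Let
$m\geq2$, and let $\lambda$ be the highest weight of $U$. By Lemma
\ref{le:G}, $\lambda+w_0\lambda$ is a weight of $V$. So
$\frs_0'=\frsl_m$ with $m=2l+1$, and $\lambda-\omega_{l+1}$ is dominant
and self-dual.

Let $a=\xi^{(2)}w\in\frs_1$, with $\xi\in V^*$ and $w\in V$, and put
$y=(\xi w)u'$. Bracketing with $V$ shows that $[u,au']=\xi[u,y]$ for all
$u,u'\in U$. Then \eqref{eq:J} gives
\[
\xi([u,u])\,y=-2(\xi[u,y])u .
\]
Choose $u$ with $\xi([u,u])\ne0$. It follows that, for fixed $\xi$, all
these $y$ lie in a space of dimension at most $m$.

Take $\xi=x_m$ and $\xi(w)=0$. Then the $y$'s span all the weight spaces
whose last coordinate is not maximal. There are at least
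$\frac lm\lvert\calW\lambda\rvert$ such weights in $\calW\lambda$. This
number exceeds $m$ if $l\geq3$, or if $l=2$ and $\lambda\ne\omega_3$. If
$l=1$ and $\lambda\ne\omega_2$, there are four such weights. If $l=1$
and $\lambda=\omega_2$, the only equivariant map $U\times U\to V$ is
skew-symmetric. So $m=5$, $U=\Lambda^2V^*$, and the bracket is the
exterior product. In type $W$ one may also take $w=\partial_5$. But
$x_5\partial_5$ has eigenvalues $\pm\frac12$ on $U$, so its rank is
$10>5$. This leaves (c).

\smallskip
\emph{Step 3: $\mu=1$ and $\kappa>0$.} If $\kappa\geq2$, then $U$ is
small by Lemma \ref{le:small}.

Let $\kappa=1$ and $m\geq2$. Take a nilpotent $e=\xi w\ne0$ in $\frs_0$,
and put $v=[u',(\xi^{(2)}w)u'']\in V$. This expression is skew-symmetric
in $u',u''\in U$. It vanishes if $eu''=0$, and hence also if $eu'=0$.
Moreover $[u',(\xi^{(3)}w)u'']=\xi v$. So $\xi v$ kills $u'+\ker e$, by
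\eqref{eq:iso}. If $v\ne0$, then $\xi v$ has a larger kernel on $U$ than
$e$. This is impossible, because $e$ is a limit of multiples of
conjugates of $\xi v$. Hence $v=0$.

The elements $\xi^{(2)}w$ span $\fra_1$ in types $S$ and $H$. So
$\kappa=1$ contradicts \eqref{eq:low} in those types. In type $W$ they
span the divergence free part of $\frs_1$, and Lemma \ref{le:small}
applies. Thus $U$ is always small, and three cases remain.

\smallskip
\noindent$\bullet$\quad $\dim U=1$. The type is $W$ and $N$ consists of
densities of nonzero weight. Then $\frs u=\calO'$, so $N_\kappa=kx^\tau$
by \eqref{eq:iso}. Hence $V=[U,N_\kappa]$ has dimension $1$ and
$\kappa=q-1$. By \eqref{eq:euler}, $c=0$, a contradiction.

\smallskip
\noindent$\bullet$\quad $U=V$ and $m\geq2$. Take $u=\partial_1$, where
$q_1=q$. In type $W$, $N$ consists of vector fields with the action
$a\cdot y=[a,y]+\lambda\dv(a)y$, and $N=S(m;\underline n)^{(1)}$ if
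$\lambda=1$. In types $S$ and $H$, $N=\frs$. By \eqref{eq:bound},
$\kappa\leq2+q/p\leq q-2$.

In types $W$ and $S$, the equation $a\cdot\partial_1=y$ can now be
solved in $\frs$ for any $y\in N_\kappa$. One integrates with respect to
$x_1$, and in the divergence free cases one corrects the divergence by a
field independent of $x_1$. So $[u,N_\kappa]=0$, a contradiction. In
type $H$, $N_\kappa$ is spanned modulo $\frs u$ at most by the function
$x_1^{(q-1)}$, whose weight is not zero. But $[u,N_\kappa]$ contains
$\partial_1$, which requires an element of weight zero outside $\frs u$.

\smallskip
\noindent$\bullet$\quad $U=V^*$ and $m\geq3$. Take $u=dx_1$. It is
killed by the $x_i\partial_j$ with $j\ne1,i$, and by
$a=\partial_3(x^\tau)\partial_2-\partial_2(x^\tau)\partial_3$. So
$[u,N]$ contains $\partial_2$, and also $[a,\partial_2]\ne0$, of degree
$\lvert\tau\rvert-3$. As $\ell\leq\lvert\tau\rvert$, this gives
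$\kappa\leq2$.

Now $N_\kappa$ is a direct summand of $S^\kappa V^*\otimes V^*$. So the
bracket gives an $\frsl_m$-invariant functional on
$V^*\otimes V^*\otimes S^\kappa V^*\otimes V^*$. It is nonzero on a
monomial of degree $\kappa+3\leq5$ which involves $x_1$ and $x_2$. The
exponents of this monomial are less than $p$ and are congruent modulo
$p$, so they are all $1$. Thus $m=\kappa+3$. On such monomials an
invariant functional is alternating, so $\kappa=1$. Hence the type is
$W$, $m=4$, and $c=-1$ by \eqref{eq:euler}. This is (b).

\smallskip
\emph{Step 4: type $K$.} Elements of $\frs$ are written as generating
functions, with $t$ the variable of weight $2$. For $0\ne\xi\in V$ let
$e=\xi^{(2)}\in\frs_0'$.

Let $\kappa=0$. Then $[u,u']=(u\vert u')1$ for a nondegenerate form.
Bracketing with $\frs_-$ gives $[u,\xi^{(4)}u']=(u\vert eu')e$. So
\eqref{eq:J} gives $(u\vert eu')eu=0$ for all $u,u'$. Hence $eU=0$, and
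(a) holds.

Let $\kappa=1$. The bracket gives a nonzero $\frs_0'$-equivariant map
$U\otimes U\to\frs_1^*$. This is impossible, because $U\otimes U$ is
generated by a vector of weight zero, and $\frs_1=S^3V\oplus V$ has no
such vector.

Let $\kappa=2$, so that $c=-2$. Apply \eqref{eq:key} with $a=t^{(2)}$.
Note that $[u,au']$ is an invariant alternating form on $U$. If it
vanishes, $U=\fra_0u$ is small. Otherwise $U$ is symplectic and
$\fra_0u$ has codimension at most $1$. Then twice the highest weight is
a sum of at most two roots, and so $U=V$. For $\kappa\geq3$, $U$ is
small by Lemma \ref{le:small}. Two cases remain, both with
$\kappa\geq2$.

\smallskip
\noindent$\bullet$\quad $U=V$. Regard $N_1$ as a subspace of
$\operatorname{Hom}(V,U)=\End(V)$. It contains
$N_1'=(S^3V)U=\frsp(V)$, so its generic element is invertible. For
$z\in N_1$ and $x\in N_\kappa$, identity \eqref{eq:J} says that
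$[z,z]x+2[z,x]z=0$. Thus
\begin{equation}\label{eq:inv}
[z,x]=0\quad\text{if $z$ is invertible and $[z,z]x=0$.}
\end{equation}

Let $\kappa=2$ and $x=\xi^{(4)}u''$. Then $x$ is killed by $\frs_{-2}$,
so $[N_1,x]=0$ by \eqref{eq:inv}. Also $[u',x]=0$, since it is an
alternating function of $eu',eu''$ and $\dim eU=1$. Bracketing with $V$
gives $[N_1,N_1']=0$. Then \eqref{eq:inv} gives $[N_1',N_2]=0$.
Bracketing with $V$ again gives $[U,N_2]=0$, a contradiction.

The case $\kappa=3$ is impossible. Indeed, the composition factors of
$N_3$ occur in $V^{\otimes4}\oplus V^{\otimes2}$, so none of them is
$V$.

Let $\kappa\geq4$ and $[u,x]=1$. By \eqref{eq:inv}, $[N_1',x]=0$. For
$z\in N_2$, identity \eqref{eq:J} then shows that $[z,x]$ kills $N_1'$.
So $[z,x]\in k\Delta$. Now \eqref{eq:J} for $u,z,x$ gives
$\frs_{-2}N_2\subseteq ku$. But $\frs_{-2}N_2\supseteq\frs_0U=U$.

\smallskip
\noindent$\bullet$\quad $\dim U=1$. Here $c\ne0$, $N$ consists of
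densities, and $hu$ is a fixed nonzero multiple of $\partial_th$. The
stabilizer of $u$ is the Poisson algebra $P$ of the functions
independent of $t$. By \eqref{eq:iso}, $\ad u$ induces a homomorphism of
$P$-modules $N/\frs u\to P$.

Suppose its image is larger than $k1$. Then it has a nontrivial
composition factor beginning with $V$. The only possible nontrivial
factor of $N/\frs u$ begins with $t^{(q_m-1)}V$. So $\kappa=2(q_m-1)$,
and \eqref{eq:euler} gives $c=0$, which is false.

So the image is $k1$, and $\kappa=\ell>4$. Let $[u,x]=1$ and
$z=t^{(2)}u$. By \eqref{eq:J}, the element $[x,z]\in\frs_0$ kills $z$
but not $u$. Hence $c+2=0$, and $N\cong\frs$. Then $\kappa=\sigma+2$, and
\eqref{eq:euler} gives $p\mid\sigma$. But $\sigma\equiv-m-3$ if
$p\nmid m+3$, and $\sigma\equiv-1$ otherwise.

\smallskip
\emph{Step 5: the Melikyan algebras.} By Lemma \ref{le:G}, $\kappa>0$.
Assume $q_2=q$, and let $u\in U$ be a weight vector killed by
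$x_1\partial_2$. Its stabilizer $\frs^u$ is graded and contains
$\frs_-$.

Suppose $\frs^u$ has an element of positive degree. Then it meets
$\frs_1=kx_1+kx_2$, so it contains $x_1$. Hence it contains
$x_1\partial_1$ and $x_1\partial_2$. These two span $\frs^u\cap\frs_0$,
since $\frs_0U\ne0$. An element of $\frs^u$ which depends on $x_2$ could
be taken by $\frs_-$ to such an element of degree $0$. So $\frs^u$
commutes with $\partial_2$.

In any case, the degrees in $\frs^u$ are at most $\sigma-3(q-1)$. As
$0\ne[u,N_\ell]\subseteq\frs^u$ and $\ell\geq\sigma$, this gives
$\kappa\geq3q-6$. That contradicts \eqref{eq:bound}.
\end{proof}

\section{Filtered even parts}

Assume now that the socle of $A$ is a nonclassical simple Lie algebra
$L$. By Lemma \ref{le:ss}, $D\subseteq\der L$ is filtered and $D_{(1)}$
acts nilpotently on $M$. The algebra $\fra=\gr D$ is as in Section 5.

There is an irreducible $D_{(0)}$-submodule $Z$ of $M$ with
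$\frs_0Z\ne0$. Indeed, if a first choice $Z$ is killed by $L_{(0)}$,
take an irreducible submodule of $LZ$, which is a nonzero quotient of
$(L/L_{(0)})\otimes Z$. Filter $M$ by applying to $Z$ the filtration of
the restricted enveloping algebra of $D$. Shift the degrees, by a
half-integer if necessary, so that the bracket is filtered and induces a
nonzero bracket on $\frm=\gr M$.

Then $\fra\oplus\frm$ is a graded Lie superalgebra, and $\frm$ is
generated under $\frs_-$ by its top component $Z$. So $\frm$ has a
unique maximal submodule $\frn$, which is graded. Put $N=\frm/\frn$. If
$[\frn,\frn]\ne0$, this ideal contains $\frs$, and \eqref{eq:J} gives
$\frs\frm\subseteq\frn$, which is false. Hence
\[
[\frn,\frn]=0 .
\]
Outside the types $S$ and $H$, the algebra $D$ is graded by (F1) and
(F2). The module induced from $Z$ then has a unique maximal submodule,
which is graded. So in those types $M\cong\frm=N$.

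If $[\frm,\frn]=0$, Theorem \ref{th:graded} applies to $N$. The other
possibility is described next.

\begin{lemma}\label{le:H}
If $[\frm,\frn]\ne0$, then $L$ is of type $H$. The quotient $\bar\frm$
of $\frm$ by the radical of the bracket is the $\frs$-module $\calO'$,
and $[1,f]$ is a fixed nonzero multiple of $D_H(f)$.
\end{lemma}
\begin{proof}
The type is $S$ or $H$. Let $\bar\frn$ be the image of $\frn$ in
$\bar\frm$. Then $\fra\oplus(N\oplus\bar\frn)$ is a Lie superalgebra in
which both odd summands are abelian. By Lemma \ref{le:small}, the bottom
of $N$ is small. So, as an $\frs$-module, $N$ is $\frs$, or else the
type is $S$ and $N=\calO'/k$.

\smallskip
Consider any such pair of abelian modules $N',N''$, where
$N'\cong\frs$ and $N''$ embeds in $\operatorname{Hom}(N',\fra)$. Then
$N''$ consists of multiples of the identity of $\frs$. To prove this,
note that $\fra$ acts on $N'$ as $\ad+\chi$, for a character $\chi$
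supported in degree $0$. By \eqref{eq:J},
$\varphi(f)g+\varphi(g)f=0$ for $\varphi\in N''$ and $f,g\in N'$.

Suppose the invariant pairing $\chi(\varphi(f))$ is not zero. Then it is
nonzero for some $f$ of top degree and some homogeneous $\varphi$. For
$g$ in the two lowest components of $N'$, $\varphi(g)=0$ by degrees. So
$\varphi(f)\in\fra_0$ kills both components, which forces
$\varphi(f)=0$. Hence the pairing vanishes, and $[\varphi(f),f]=0$ for
all $f$. By a theorem of Bre\v sar and Zhao \cite[Theorem 3.2]{BZ}, such
a linear map from a perfect Lie algebra to a module without invariants
is a module homomorphism. So $\varphi$ is a scalar.

\smallskip
Suppose the type is $S$ and $N=\calO'/k$. Then $Z\cong V$, and $\frm$ is
a quotient of $W(m;\underline n)$. So an irreducible submodule of
$\bar\frn$ is trivial or is $\frs$. In the first case $N$ embeds in
$\frd$. In the second case $\dim N=1$, by the above. Both are absurd.

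Therefore $N=\frs$ and $\bar\frn=kz$, where $[z,\tilde f]=f$ for any
lift $\tilde f\in\bar\frm$ of $f\in\frs$. The extension does not split,
because $Z$ generates $\bar\frm$. Identity \eqref{eq:J} gives
$f\tilde f=0$. Applying $a\in\frs$ to $[\tilde f,\tilde f]$ gives
\begin{equation}\label{eq:test}
[a,f]=0\ \text{ and }\ f\notin[a,\frd]\quad\Longrightarrow\quad
a\tilde f=0 .
\end{equation}

\smallskip
\emph{Type $S$.} The module induced from the top of $\frs$ is the
truncated $\Omega^{m-2}$. So $\bar\frm$ is a quotient of it, and $z$
defines a nonzero invariant functional on the closed forms.

This functional kills the exact forms. For $m\geq4$ they are generated
by a nontrivial irreducible $\frs_0$-module. For $m=3$, the only exact
form to consider is $dx^\tau$. For $\alpha=x_1dx_2+x^\tau dx_3$ and
$f=d\alpha$ one has $f\cdot\alpha=2dx^\tau$, so $f\tilde f=0$ disposes
of it.

The cohomology is spanned by the forms $x_J^{\tau}dx_J$, where
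$x_J^\tau=\prod_{j\in J}x_j^{(q_j-1)}$ and $\lvert J\rvert=m-2$. For
$J=\{3,\dots,m\}$, say, this form is $a\cdot(x_2dx_J)$ with
$a=x_J^\tau\partial_2$. Here $x_2dx_J$ lifts $\partial_1$, and
$\partial_1\notin[a,\frd]$. By \eqref{eq:test} the functional is zero, a
contradiction.

\smallskip
\emph{Type $H$.} Write $\frs=\calO'/k$. Let $\int$ denote the
coefficient of $x^\tau$, and let $y_1$ be the variable conjugate to
$x_1$. As $\int fg$ is an invariant form, the extension has a cocycle
$(a,f)\mapsto\int\delta(a)f$, for a homogeneous outer derivation
$\delta$. By (F2), one may take $\delta$ to be a multiple of
$\ad x^\tau$ or, after renumbering, one of the following, with
$c_1\ne0$:
\begin{itemize}
\item $\delta=\sum c_i\ad x_i^{(q_i)}$. Take $f=y_1$, and let $a$ be
$x^\tau$ with the factor in $x_1$ removed.
\item $\delta=\sum c_i\partial_i^{p^j}$. Take $f=x_1^{(q_1-1)}$, and let
$a$ be $x^\tau$ with the factor in $x_1$ replaced by $x_1^{(p^j)}$.
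\item $\delta=c_1\Delta$. Take $f=x_1^{(i)}y_1^{(i)}$, and let $a$ be
the complementary monomial. Here $i=1$, unless $p$ divides
$\lvert\tau\rvert-4$. In that case $m\geq4$, and $i=2$ is taken.
\end{itemize}
In each case $[a,f]=0$ and $\int\delta(a)f\ne0$. Also
$f\notin[a,\frd]$. In the second case this is because $y_1$ occurs in
every monomial of $[a,\frd]$. In the other two, the degrees allow only
$[a,\frp]$, in which $f$ does not occur. This contradicts
\eqref{eq:test}.

So $\delta$ is a multiple of $\ad x^\tau$. The cocycle is then a
multiple of $\{a,f\}(0)$, and $\bar\frm=\calO'$.
\end{proof}

\begin{theorem}\label{th:Cartan}
If the socle of $A$ is a nonclassical simple Lie algebra, then $\frg$ is
an ample subalgebra of $K(2r+1\vert1)$, $E(4,4)$, $E(5,10)$ or
$H(2r\vert1)$.
\end{theorem}
\begin{proof}
There are four cases: (a), (b), (c) of Theorem \ref{th:graded}, and the
case (d) of Lemma \ref{le:H}. Let $\calG$ be the corresponding
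superalgebra, in the order of the statement. Let $U$ be the bottom of
$N$ in (a)--(c), and let $U=k1\subseteq\bar\frm$ in (d). By
\eqref{eq:euler} and the descriptions above, $U$ is the fiber of
$\calG_{\bar1}$.

\smallskip
First, $U$ is a quotient of the lowest component of $\frm$. This is
clear in (a) and (b), where $\frm=N$. In (c), $N$ is the truncated
$d\Omega^1$. Indeed, $x_1^{(2)}\partial_3$ and
$\partial_2(x^\tau)\partial_1-\partial_1(x^\tau)\partial_2$, applied in
turn to $dx_3\wedge dx_2$, give $\pm d(x^\tau dx_1)$, which generates
$d\Omega^1$. So in both (c) and (d), $Z\cong V^*$, and $\frm$ is a
quotient of the truncated $\Omega^1$. The space $U$ is a quotient of the
forms with linear coefficients, $V^*\otimes V^*$. It must be shown that
the constant forms vanish in $\frm$.

If they do not, then $\frm=\Omega^1$. Let $w\in M$ lift $dx^\tau$. Then
$Z\oplus kw$ is a module for $\frs_0=L_{(0)}/L_{(1)}$. It splits,
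because no weight of $V^*$ is zero or a root on the diagonal torus. So
$M$ has a nonzero vector killed by $L_{(0)}$, and hence a one
dimensional $D_{(0)}$-submodule. Then
$\dim M\leq\dim\calO(m;\underline n)<\dim\frm$, which is absurd.

\smallskip
Thus there is a $D_{(0)}$-homomorphism $M\to U$. By \eqref{eq:coind} it
gives a filtered $L$-homomorphism $\iota:M\to\calT(U)$. Its kernel is
stable under $L$ and $D_{(0)}$, hence under $D$ by (F2). So $\iota$ is
injective.

The degrees in $M$ are at least $-1$, so $A=[M,M]=A_{(-\mu)}$. The
projection $A\to A/A_{(1-\mu)}=\frs_{-\mu}$ gives an $L$-homomorphism
$j$ from $A$ to $\calT(\frs_{-\mu})$, which is $W((m))$ or $K((m))$. It
extends the inclusion of $L$. Since $[j(a),s]=[a,s]$ for $s\in L$, and
$L$ has trivial centralizer, $j$ is an injective homomorphism of Lie
algebras.

Compare the values at the origin of $j[x,y]$ and $[\iota x,\iota y]$.
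The latter is computed by the formula in $\calG$, which makes sense on
all of $\calT(U)$. After rescaling $\iota$, their leading terms agree,
by Theorem \ref{th:graded} and Lemma \ref{le:H}. In (a) and (c) there
are no other terms. In (b) and (d) the difference factors through the
square of the lowest component of $\frm$. So it is an
$\frsl_4$-homomorphism $V^*\otimes V^*\to V$, or an
$\frsp_m$-homomorphism $V^{\otimes4}\to V$, and hence is $0$. By
\eqref{eq:coind},
\[
j[x,y]=[\iota x,\iota y]\qquad\text{for all }x,y\in M .
\]

In case (c) it remains to see that the forms $\iota x$ are closed. As
$j(A)$ normalizes $L$, its elements have constant divergence. That is,
$d(\iota x\wedge\iota y)$ is constant. Put $\eta(x)=(d\iota x)(0)$. Take
$x$ with zero image in the lowest component of $\frm$, and
$y\in L_{(1)}M$. The linear part of $d(\iota x\wedge\iota y)$ gives
$\eta(x)\wedge\frs_1U=0$. Differentiating, $\eta(x)\wedge U=0$, so
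$\eta(x)=0$. Hence $\eta$ factors through an $\frsl_5$-homomorphism
$V^*\otimes V^*\to\Lambda^3V^*$, and is $0$. By \eqref{eq:coind},
$d\iota x=0$ for all $x$.

In all cases, then, $j(A)\subseteq\calG_{\bar0}$. So $A=L+A_{(1)}$.
Therefore $\iota(ax)$ and $j(a)\iota(x)$ agree at the origin, and by
\eqref{eq:coind} they are equal. Thus $(j,\iota)$ embeds $\frg$ in
$\calG$ as an ample subalgebra.
\end{proof}

This completes the proof of Theorem \ref{th:main}.

\section{Final remarks}

The arguments in Section 4 show where the extended Freudenthal Magic
Square of \cite{CE1,CE2} leaves the list. For the pairs
\[
(C_3,\omega_3),\ (A_5,\omega_3),\ (D_6,\omega_6),\ (E_7,\omega_7),\
(C_4,\omega_3),\ (B_6,\omega_6),
\]
the number in \eqref{eq:num} is $3/2$ or $3$. In characteristic $3$
these pairs give the column of the square attached to $S_{4,2}$. The
relation $3=0$ in the proof of Lemma \ref{le:OTS} is what discards the
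highest short roots of $A_2$, $C_3$ and $F_4$. These correspond to the
orthogonal triple systems $J_0/k1$ of \cite[\S4]{CE2}.

Theorem \ref{th:main} does not settle the whole conjecture in
\cite{Lei}, since superalgebras with reducible odd part are not covered.
For them the even part may have a radical, so Lemma \ref{le:ss} fails.
The isomorphism problem within the families in (iii) has not been
considered. Characteristic $3$ is not covered either, as the
classification of simple Lie algebras used throughout requires $p>3$.

\begin{thebibliography}{BouZub}

\bibitem[BGP]{BGP} G.~Benkart, T.~Gregory and A.~Premet, \emph{The
recognition theorem for graded Lie algebras in prime characteristic},
Mem. Amer. Math. Soc. \textbf{197} (2009).

\bibitem[Bla]{Bla} R.J.~Blattner, \emph{Induced and produced
representations of Lie algebras}, Trans. Amer. Math. Soc. \textbf{144}
(1969), 457--474.

\bibitem[Blo]{Blo} R.E.~Block, \emph{Determination of the differentiably
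simple rings with a minimal ideal}, Ann. of Math. \textbf{90} (1969),
433--459.

\bibitem[BGL]{BGL} S.~Bouarroudj, P.~Grozman and D.~Leites,
\emph{Classification of finite dimensional modular Lie superalgebras
with indecomposable Cartan matrix}, SIGMA \textbf{5} (2009), 060.

\bibitem[BouZub]{BouZub} S.~Bouarroudj and A.N.~Zubkov,
\emph{Almost-simple algebraic supergroups}, arXiv:2511.16293.

\bibitem[BZ]{BZ} M.~Bre\v sar and K.~Zhao, \emph{Biderivations and
commuting linear maps on Lie algebras}, J. Lie Theory \textbf{28}
(2018); arXiv:1801.01109.

\bibitem[ChK]{ChK} S.-J.~Cheng and V.G.~Kac, \emph{Structure of some
$\mathbb Z$-graded Lie superalgebras of vector fields}, Transform.
Groups \textbf{4} (1999), 219--272.

\bibitem[CE1]{CE1} I.~Cunha and A.~Elduque, \emph{An extended
Freudenthal Magic Square in characteristic $3$}, arXiv:math/0605379.

\bibitem[CE2]{CE2} I.~Cunha and A.~Elduque, \emph{The extended
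Freudenthal Magic Square and Jordan algebras}, arXiv:math/0608191.

\bibitem[Eld06]{Eld06} A.~Elduque, \emph{New simple Lie superalgebras in
characteristic $3$}, J. Algebra \textbf{296} (2006), 196--233.

\bibitem[Eld07]{Eld07} A.~Elduque, \emph{Some new simple modular Lie
superalgebras}, Pacific J. Math. \textbf{231} (2007), 337--359.

\bibitem[Kac77]{Kac77} V.G.~Kac, \emph{Lie superalgebras}, Adv. Math.
\textbf{26} (1977), 8--96.

\bibitem[Kac98]{Kac98} V.G.~Kac, \emph{Classification of
infinite-dimensional simple linearly compact Lie superalgebras}, Adv.
Math. \textbf{139} (1998), 1--55.

\bibitem[KS]{KS} A.I.~Kostrikin and I.R.~Shafarevich, \emph{Graded Lie
algebras of finite characteristic}, Math. USSR Izv. \textbf{3} (1969),
237--304.

\bibitem[Lei]{Lei} D.~Leites, \emph{Towards classification of simple
finite dimensional modular Lie superalgebras}, arXiv:0710.5638.

\bibitem[Pre]{Pre} A.~Premet, \emph{Weights of infinitesimally
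irreducible representations of Chevalley groups over a field of prime
characteristic}, Math. USSR Sb. \textbf{61} (1988), 167--183.

\bibitem[PS]{PS} A.~Premet and H.~Strade, \emph{Classification of finite
dimensional simple Lie algebras in prime characteristics},
arXiv:math/0601380.

\bibitem[SNR]{SNR} M.~Scheunert, W.~Nahm and V.~Rittenberg,
\emph{Classification of all simple graded Lie algebras whose Lie algebra
is reductive. I, II}, J. Math. Phys. \textbf{17} (1976), 1626--1644.

\bibitem[Shc]{Shc} I.~Shchepochkina, \emph{The five exceptional simple
Lie superalgebras of vector fields and their fourteen regradings},
Represent. Theory \textbf{3} (1999), 373--415.

\bibitem[Skr]{Skr} S.~Skryabin, \emph{The normal shapes of the
symplectic and contact forms over algebras of divided powers},
arXiv:1906.11496.

\bibitem[Str]{Str} H.~Strade, \emph{Simple Lie algebras over fields of
positive characteristic. I. Structure theory}, de Gruyter, Berlin, 2004.

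\bibitem[Taf]{Taf} E.J.~Taft, \emph{Invariant Wedderburn factors},
Illinois J. Math. \textbf{1} (1957), 565--573.

\bibitem[Zub]{Zub} A.N.~Zubkov, \emph{Quasi-reductive supergroups with
small even parts}, arXiv:2602.14597.

\end{thebibliography}

\end{document}
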